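# Large deviations from the circular law without Gaussian tails

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an $n\times n$ matrix with i.i.d. real or complex entries of variance one, whose density lies in $L^p$ for some $p>1$. For stretched exponential tails of exponent $\alpha\in(0,2)$, we prove a large deviation principle at speed $n^{1+\alpha/2}$ for the eigenvalue distribution of $X/\sqrt n$, and we compute the exact cost of emptying a disc. For sub-Gaussian tails, we prove that every fixed deviation from the circular law has probability at most $e^{-cn^2}$. The proofs use the decomposition of Bordenave and Caputo into a sparse matrix of large entries and a free bulk. To apply it to non-normal matrices, we show that Girko's Hermitization fails only with probability $e^{-cn^2}$, by counting invariant subspaces of dimension proportional to $n$.

## 1. Introduction

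Let $\mathbb F$ be $\mathbb R$ or $\mathbb C$, and let $\beta=\dim_{\mathbb R}\mathbb F$. Let $\xi$ be an $\mathbb F$-valued random variable satisfying

**(D)** $\mathbb E|\xi-\mathbb E\xi|^2=1$, and $\xi$ has a density in $L^p(\mathbb F)$ for some $p\in(1,\infty)$.

Let $X$ be an $n\times n$ matrix of independent copies of $\xi$, and put $M=X/\sqrt n$. For an $N\times N$ matrix $B$ with eigenvalues $\lambda_i(B)$ and singular values $s_1(B)\ge\dots\ge s_N(B)$, write
$$\mu_B=\frac1N\sum_i\delta_{\lambda_i(B)},\qquad m_q(B)=\frac1N\sum_i s_i(B)^q .$$
By the circular law [18], $\mu_M$ converges to the uniform measure $\mu_\circ$ on the unit disc. We study the large deviations from this limit.

### 1.1 What was known

*Gaussian entries.* The joint density of the eigenvalues is explicit. It gives a large deviation principle (LDP) for $\mu_M$ at speed $n^2$, due to Ben Arous and Zeitouni [4] and to Petz and Hiai [14]. In the complex case, Chafaï, Hardy and Maïda [7] proved concentration at speed $n^2$ in the Wasserstein distance $W_1$. They remarked that they did not know how to deduce it from the Gaussian nature of the entries.

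*Non-Gaussian entries.* To our knowledge, no LDP for $\mu_M$ was known for any non-Gaussian $\xi$. The strongest result we know of is due to Han [13, Theorem 1.3] and concerns one particular deviation. He shows that, for $r<1$, the spectral radius of $M$ is at most $r$ with probability at most $e^{-cn^2}$. He assumes that $\xi$ is centered and sub-Gaussian with a bounded density, and that $\mathbb E\xi^2=0$ in the complex case.

*Hermitian matrices.* Bordenave and Caputo [6] proved an LDP at speed $n^{1+\alpha/2}$ for Wigner matrices with stretched exponential tails. Their idea is that the large entries form a sparse matrix, that the rest stays typical and free from it, and that the sparse matrix carries the whole cost. The idea was extended to covariance matrices by Groux [11], and to other Hermitian observables by Augeri [1, 2].

The Hermitian proofs rely on the stability of the spectrum under perturbations of small rank or small norm. Non-normal matrices have no such stability. The usual substitute is a lower bound on $|\det(M-z)|$ at a fixed $z$. Even for Gaussian entries, however, this determinant is exponentially smaller than its typical value with probability at least $e^{-O(n)}$. Estimates at a fixed $z$ therefore cannot reach speeds above $n$.

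### 1.2 Results

Our tail assumption is the following.

**(T)** There are $\alpha\in(0,2)$ and a Borel function $\psi:\mathbb F\to[0,\infty]$, with $\psi(0)=0$, $\psi(tx)=t^\alpha\psi(x)$ for $t>0$, and $a:=\inf_{|x|=1}\psi(x)\in(0,\infty)$, such that:

- **(T1)** for each $\theta\in(0,1)$ there is $t_0$ with $\mathbb E[e^{\theta\psi(\xi)};|\xi|>t_0]<\infty$;
- **(T2)** $\liminf_{t\to\infty}t^{-\alpha}\log\mathbb P(|\xi/t-x|<\gamma)\ge-\psi(x)$ for all $x\in\mathbb F$ and $\gamma>0$.

This contains the tail class of [6], in which $-t^{-\alpha}\log\mathbb P(|\xi|\ge t)\to a\in(0,\infty)$ and, for large $|\xi|$, the phase of $\xi$ is independent of $|\xi|$ with some law $\vartheta$. There one takes $\psi(x)=a|x|^\alpha$ if $x/|x|\in\operatorname{supp}\vartheta$, and $\psi(x)=\infty$ otherwise. After scaling, (D) and (T) hold for the exponential, Laplace and Gamma laws, for Weibull laws of shape $\alpha<2$, and for products of two or more independent centered Gaussians.

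For $B\in\mathbb C^{N\times N}$, $z\in\mathbb C$ and $w>0$, put
$$L_B(z,w)=\frac1{2N}\log\det\big((B-z)^*(B-z)+w^2\big),\qquad U_B(z)=\sup_{w>0}\Big\{L_B(z,w)-\frac{w^2}2\Big\}.$$
We check in Section 2 that
$$\mu_B^w=\frac1{2\pi}\Delta_zL_B(\cdot,w),\qquad \mathfrak b_B=\frac1{2\pi}\Delta U_B$$
are probability measures. By [19], $\mathfrak b_B$ is the Brown measure of the sum of $B$ and a free circular element. The proofs do not use this fact.

Let $d$ be a metric for the weak topology on $\mathcal P(\mathbb C)$. Define
$$\Psi(B)=\frac1N\sum_{i,j}\psi(B_{ij}),\qquad J(\mu)=\lim_{\delta\downarrow0}\ \inf\big\{\Psi(B):N\ge1,\ B\in\mathbb F^{N\times N},\ d(\mathfrak b_B,\mu)<\delta\big\}.$$

**Theorem 1.** *Assume (D) and (T). Then $\mu_M$ satisfies the LDP in $\mathcal P(\mathbb C)$ with speed $n^{1+\alpha/2}$ and good rate function $J$. The only zero of $J$ is $\mu_\circ$.*

Each $\mathfrak b_B$ has density at most $1/\pi$ by [3]. Hence $J(\mu)=\infty$ unless $\mu$ also has density at most $1/\pi$.

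The variational problem can be solved for holes. Let $D_r=\{|z|<r\}$.

**Theorem 2.** *Assume (D) and (T). For every $r>0$,*
$$\lim_{\delta\downarrow0}\limsup_{n\to\infty}\frac{\log\mathbb P(\mu_M(D_r)\le\delta)}{n^{1+\alpha/2}}=-a\,(1+r^2)^{\alpha/2},$$
*and the same holds with $\liminf$ in place of $\limsup$.*

The cost does not vanish as $r\to0$. The optimal strategy in our proof places the large entries along long directed cycles.

**Theorem 3.** *Assume (D), and that $\mathbb Ee^{\theta|\xi|^2}<\infty$ for some $\theta>0$. For every $r>0$ there is $c>0$ such that, for all large $n$,*
$$\mathbb P\big(W_1(\mu_M,\mu_\circ)\ge r\big)\le e^{-cn^2}.$$
*For $r<1/6$ and large $n$, this probability is at least $e^{-Cn^2}$.*

Theorem 3 contains Han's bound. It also removes the condition $\mathbb E\xi^2=0$, which he expected to be unnecessary [13, Remark 1.4].

All three theorems rest on the following estimate, which needs no assumption on means or tails.

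**Theorem 4.** *Let $p\in(1,\infty)$, $K,R\ge1$, $q\in(0,1]$ and $\varepsilon\in(0,1)$. There are $\eta\in(0,\varepsilon)$, $c>0$ and $n_0$ with the following property. Let $n\ge n_0$, and let $M$ be any $n\times n$ random matrix such that $\sqrt n\,M$ has independent $\mathbb F$-valued entries with densities of $L^p$ norm at most $K$. Then*
$$\mathbb P\big(m_q(M)\le R,\ d(\mu_M,\mu_M^\eta)>\varepsilon\big)\le e^{-cn^2}.$$

*Scope.* The density assumption is not needed in the Hermitian theorem of [6], but our proof uses it in an essential way. Discrete laws are not covered. In the sub-Gaussian case we determine the speed, but not a rate function.

### 1.3 Method

To prove Theorem 4, we bound the determinant from below at the eigenvalues themselves, rather than at a fixed point. A count of the $k$-dimensional invariant subspaces, with $k$ a small multiple of $n$, shows that the products $\prod_{i\in I,\,l\notin I}|\lambda_i-\lambda_l|$ with $|I|=k$ are not too small (Section 3). This bounds the logarithmic energy of $\mu_M$. Positivity of the energy then forces $\mu_M$ to be close to $\mu_M^\eta$ (Section 4).

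The count is of Kac–Rice type, in the spirit of the Gaussian computation of Edelman, Kostlan and Shub [10]. Smearing point charges and using positivity of the energy is standard for Coulomb gases; see [7].

The measure $\mu_M^\eta$ depends only on the singular values of the matrices $M-z$, so the strategy of [6] applies to it (Sections 5 and 6). Writing the rate function as a lower semicontinuous envelope is in the spirit of [2].

## 2. Regularized potentials

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_2$ for the Hilbert–Schmidt norm, and $|\mathcal A|$ for Lebesgue measure. We use the following standard facts; see [5] and [15].

- **Weyl's inequality.** If $\phi$ is increasing and $x\mapsto\phi(e^x)$ is convex, then $\sum\phi(|\lambda_i(B)|)\le\sum\phi(s_i(B))$.
- For $0<q\le1$, $m_q$ is subadditive, and $\log(1+x)\le q^{-1}\log(1+x^q)\le x^q/q$ for $x\ge0$.
- For $0<\alpha\le2$, $m_\alpha(B)\le N^{-1}\sum_{i,j}|B_{ij}|^\alpha$.
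- Let $u$ be subharmonic on $\mathbb C$, with $u(z)=\log|z|+o(1)$ at infinity. Then $\nu=\Delta u/2\pi$ is a probability measure and $u(z)=\int\log|z-\zeta|\,d\nu(\zeta)$. Moreover, $\int\log_+(|\zeta|/r)\,d\nu(\zeta)$ is the mean of $u-\log r$ on the circle $|z|=r$.

Fix real functions $f_j\in C_c^\infty(\mathbb C)$ whose span is dense in $C_0(\mathbb C)$. Scale them so that $\|f_j\|_\infty$, $\|\nabla f_j\|_\infty$, $\|\nabla f_j\|_{L^2}$ and $\|\Delta f_j\|_{L^1}$ are at most $1$. Throughout, including in Theorem 4, we take
$$d(\mu,\nu)=\sum_{j\ge1}2^{-j}\Big|\int f_j\,d(\mu-\nu)\Big|.$$
For $\eta>0$, put
$$U_B^\eta(z)=\sup_{w>0}\{L_B(z,w)-(w-\eta)^2/2\}.$$

**Lemma 5.** *Let $B,B'\in\mathbb C^{N\times N}$ and $q,\eta\in(0,1]$.*

1. *$L_B(\cdot,w)$ is smooth, subharmonic and $1/(2w)$-Lipschitz. Also $0\le\partial_wL_B\le1/w$.*
2. *$|L_B(z,w)-L_{B'}(z,w)|\le m_q(B-B')/(qw^q)$.*
3. *The supremum defining $U_B^\eta$ is attained in $[\eta,1+\eta]$, and $|U_B^\eta-U_B|\le2\eta$.*
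4. *$\mu_B^w$ and $\mathfrak b_B$ are probability measures, $\mathfrak b_0=\mu_\circ$, and*
$$d(\mathfrak b_B,\mathfrak b_{B'})\le\|U_B-U_{B'}\|_\infty\le4\eta+\frac{m_q(B-B')}{q\eta^q}.\tag{1}$$
5. *For each $R$, the family $\{\mathfrak b_B:m_q(B)\le R\}$, over all dimensions, is tight.*

*Proof.* (1) By Cauchy–Binet, $\det((B-z)^*(B-z)+w^2)$ is a sum of squared moduli of polynomials in $z$, so its logarithm is subharmonic. The other claims follow from $L_B=\frac1{2N}\sum_i\log(s_i(B-z)^2+w^2)$.

(2) Put $\mathcal H(Z)=\begin{pmatrix}0&Z\\Z^*&0\end{pmatrix}$. Then $L_B=\frac1{2N}\log|\det(\mathcal H(B-z)-iw)|$. We have $\|(\mathcal H(B'-z)-iw)^{-1}\|\le1/w$, and $|\det(I+Z)|\le\prod(1+s_i(Z))$ for every $Z$. Hence
$$L_B-L_{B'}\le\frac1N\sum_i\log\big(1+s_i(B-B')/w\big).$$
Now exchange $B$ and $B'$.

(3) For $0\le\eta\le1$, the function $L_B-(w-\eta)^2/2$ increases for $w\le\eta$ and decreases for $w\ge1+\eta$. So both suprema may be restricted to $w\le2$. On that range the two penalties differ by at most $2\eta$.

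(4) By (3), $U_B^\eta$ is continuous and subharmonic, and hence so is its uniform limit $U_B$. At infinity, $L_B(z,w)=\log|z|+O(1/|z|)$ uniformly for bounded $w$. So both Laplacians give probability measures. Direct maximization gives $U_0(z)=(|z|^2-1)/2$ for $|z|\le1$ and $U_0(z)=\log|z|$ otherwise, so $\mathfrak b_0=\mu_\circ$. The displayed bound follows from parts (2) and (3).

(5) For $|z|=r$ we have $U_B(z)\le L_B(z,1)\le\frac1N\sum_i\log(r+1+s_i(B))$. Therefore
$$\int\log_+(|\zeta|/r)\,d\mathfrak b_B(\zeta)\le\frac{1+m_q(B)}{qr^q}.\qquad\square$$

## 3. Counting invariant subspaces

We begin with a crude bound on linear images of a product measure. Sharper bounds are in [16].

**Lemma 6.** *Let $p\in(1,\infty]$. Let $y\in\mathbb F^n$ be a random row vector such that $\sqrt n\,y$ has independent entries with densities of $L^p$ norm at most $K$. If $V\in\mathbb F^{n\times k}$ and $s_k(V)\ge1$, then for every Borel set $\mathcal A\subset\mathbb F^k$,*
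$$\mathbb P(yV\in\mathcal A)\le K^k\Big[\big(n\sqrt{e/k}\big)^{\beta k}|\mathcal A|\Big]^{1-1/p}.$$

*Proof.* By Cauchy–Binet, some $k$ rows of $V$ form a matrix whose determinant has modulus at least $\binom nk^{-1/2}\ge(k/en)^{k/2}$. Condition on the coordinates of $y$ outside these $k$ indices. The remaining $k$ coordinates of $\sqrt n\,y$ must lie in a set of measure at most $(n\sqrt{e/k})^{\beta k}|\mathcal A|$. Apply Hölder's inequality. $\square$

Fix $2\le k<n$. Write $M=\binom HY$, where $H$ consists of the first $n-k$ rows. Split the identity matrix in the same way, as $\binom P{P'}$. Put
$$H_z=H-zP,\qquad\mathcal V(z)=\det(H_zH_z^*)^{1/2}.$$

Suppose that $M$ has distinct eigenvalues $\lambda_1,\dots,\lambda_n$. Call $I\subset\{1,\dots,n\}$ *admissible* if $|I|=k$ and, when $\mathbb F=\mathbb R$, the set $\{\lambda_i:i\in I\}$ is closed under conjugation. Define
$$\operatorname{Res}(I)=\prod_{i\in I,\ l\notin I}|\lambda_i-\lambda_l|,$$
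$$\Theta(M)=\prod_{j\le k}(1+s_j(M))^{-2\beta k}\sum_{I\text{ admissible}}\bigg(\frac{\prod_{i\in I}\mathcal V(\lambda_i)}{\operatorname{Res}(I)}\bigg)^\beta.$$
If $M$ has a repeated eigenvalue, put $\Theta(M)=0$.

**Proposition 7.** *Let $H\in\mathbb F^{(n-k)\times n}$ be deterministic. Suppose that $\sqrt n\,Y$ has independent $\mathbb F$-valued entries with densities bounded by $K$. Then, for an absolute constant $C_0\ge1$,*
$$\mathbb E\,\Theta(M)\le K^{k^2}(C_0n/k)^{\beta k^2}.$$

*Proof.* All constants in this proof are absolute. On a space of matrices of real dimension $D$, let $\varphi_\sigma(Z)=\sigma^{-D}e^{-\pi\|Z\|_2^2/\sigma^2}$. This is a probability density. Put
$$\Omega=\{V\in\mathbb F^{n\times k}:1<s_k(V),\ s_1(V)<2\},$$
$$F(T)=\det(I_k+T^*T)^{-\beta k}\prod_{j\le k}\mathcal V(\lambda_j(T))^\beta\qquad(T\in\mathbb F^{k\times k}).$$
The set $\Omega$ is open and $F$ is continuous. We estimate in two ways the integral
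$$\Xi_\sigma=\int_{\mathbb F^{k\times k}}\int_\Omega F(T)\,\varphi_\sigma(MV-VT)\,dV\,dT.$$

**Step 1: an upper bound on $\mathbb E\,\Xi_\sigma$.** Define the linear map $\mathcal L_TV=HV-PVT$. Then
$$\varphi_\sigma(MV-VT)=\varphi_\sigma(\mathcal L_TV)\,\varphi_\sigma(YV-P'VT).$$
Lemma 6 with $p=\infty$ bounds the density of each of the $k$ independent rows of $YV$. So, for $V\in\Omega$,
$$\mathbb E\,\varphi_\sigma(YV-P'VT)\le K^{k^2}\big(n\sqrt{e/k}\big)^{\beta k^2}.\tag{2}$$

We claim that
$$\det(\mathcal L_T\mathcal L_T^*)^{1/2}\ge\prod_{j\le k}\mathcal V(\lambda_j(T)).\tag{3}$$
The left side is unchanged by complexification and by unitary conjugation of $T$. So we may assume that $T$ is upper triangular. If $v_1,\dots,v_k$ are the columns of $V$, then column $j$ of $\mathcal L_TV$ is
$$H_{T_{jj}}v_j-\sum_{l<j}T_{lj}Pv_l.$$
Thus the matrix of $\mathcal L_T$ is block lower triangular, with rectangular diagonal blocks $H_{T_{jj}}$.

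The left side of (3) is the product, over the rows of this matrix, of the distance from each row to the span of the earlier rows. For a row in block $j$, project onto the coordinates of $v_j$. This annihilates the rows of earlier blocks and does not increase the distance. The projected distances in block $j$ have product $\mathcal V(T_{jj})$, which proves (3).

If $F(T)>0$, then $\mathcal L_T$ is onto by (3), and its kernel has real dimension $\beta k^2$. On $\Omega$ we have $1\le e^{4\pi k^2}e^{-\pi k\|V\|_2^2}$. Integrating separately over the kernel and its orthogonal complement gives
$$\int_\Omega\varphi_\sigma(\mathcal L_TV)\,dV\le e^{4\pi k^2}k^{-\beta k^2/2}\prod_{j\le k}\mathcal V(\lambda_j(T))^{-\beta}.\tag{4}$$

Let $\Gamma$ be a $k\times k$ Gaussian matrix with density $\varphi_1$. In the identity $1=\iint\varphi_1(\Gamma)\varphi_1(\Gamma')\,d\Gamma'\,d\Gamma$, substitute $\Gamma'=T\Gamma$, and then replace $\Gamma$ by $(I_k+T^*T)^{-1/2}\Gamma$. This gives
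$$1=\mathbb E|\det\Gamma|^{\beta k}\int\det(I_k+T^*T)^{-\beta k}\,dT.$$
We have $\mathbb E|\det\Gamma|^2=k!\,(\beta/2\pi)^k\ge(k/2\pi e)^k$ and $\beta k\ge2$. So Jensen's inequality gives
$$\int\det(I_k+T^*T)^{-\beta k}\,dT\le(2\pi e/k)^{\beta k^2/2}.\tag{5}$$
Combining (2), (4) and (5), we obtain, for every $\sigma>0$,
$$\mathbb E\,\Xi_\sigma\le K^{k^2}\big(Cnk^{-3/2}\big)^{\beta k^2}.\tag{6}$$

**Step 2: a lower bound on $\Xi_\sigma$ as $\sigma\to0$.** Fix $M$ with distinct eigenvalues. Each admissible $I$ determines a $k$-dimensional invariant subspace $E_I\subset\mathbb F^n$. Choose disjoint open neighbourhoods of these finitely many subspaces in the Grassmannian. Let $\Omega_I$ be the set of $V\in\Omega$ whose range lies in the neighbourhood of $E_I$.

Fix $I$. Take a unitary matrix $(Q,Q_\perp)$ over $\mathbb F$ such that the columns of $Q$ span $E_I$. Write
$$MQ=QT_0,\qquad MQ_\perp=QB_0+Q_\perp N_0.$$
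The eigenvalues of $T_0$ are $(\lambda_i)_{i\in I}$, and those of $N_0$ are $(\lambda_l)_{l\notin I}$.

Let $\mathcal G=\{g\in\mathbb F^{k\times k}:1<s_k(g),\ s_1(g)<2\}$ and $T_g=g^{-1}T_0g$. Change variables by
$$V=Qg+\sigma Q_\perp W,\qquad T=T_g+\sigma Z,$$
where $g\in\mathcal G$, $W\in\mathbb F^{(n-k)\times k}$ and $Z\in\mathbb F^{k\times k}$. This map is injective, with Jacobian $\sigma^{\beta nk}$. Moreover,
$$\sigma^{-1}(MV-VT)=Q(B_0W-gZ)+Q_\perp(N_0W-WT_g-\sigma WZ).$$
For fixed $(g,W,Z)$, the matrix $V$ lies in $\Omega_I$ once $\sigma$ is small. By Fatou's lemma, the contribution of $\Omega_I$ to $\Xi_\sigma$ has lower limit at least
$$\int_{\mathcal G}F(T_g)\iint\varphi_1(B_0W-gZ)\,\varphi_1(N_0W-WT_g)\,dZ\,dW\,dg.$$
The map $W\mapsto N_0W-WT_g$ has eigenvalues $\lambda_l-\lambda_i$, for $i\in I$ and $l\notin I$. Integrating first in $Z$ and then in $W$, the last display equals
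$$\operatorname{Res}(I)^{-\beta}\int_{\mathcal G}F(T_g)\,|\det g|^{-\beta k}\,dg.$$

For $g\in\mathcal G$ we have $|\det g|\le2^k$ and $s_j(T_g)\le2s_j(T_0)\le2s_j(M)$. Hence
$$\det(I_k+T_g^*T_g)\le4^k\prod_{j\le k}(1+s_j(M))^2.$$
The set $\mathcal G$ contains the open operator-norm ball of radius $1/2$ about $\frac32I_k$. Since $\varphi_1\le1$ and $\mathbb P(\|\Gamma\|<C\sqrt k)\ge1/2$, scaling gives $|\mathcal G|\ge(c/\sqrt k)^{\beta k^2}$. Summing over $I$,
$$\liminf_{\sigma\to0}\Xi_\sigma\ge(c'/\sqrt k)^{\beta k^2}\,\Theta(M).$$
Take expectations, and use Fatou's lemma and (6). $\square$

## 4. Proof of Theorem 4

In this section $M$ is as in Theorem 4. For $\kappa\in(0,1/4)$ and large $n$, fix an even integer $k\in[\kappa n,2\kappa n]$. Put
$$\rho=k/n,\qquad\eta=\kappa^2,\qquad L(z)=L_M(z,\eta).$$
We first show that regularization has little effect on the rectangular matrices $H_z$.

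**Lemma 8.** *Let $\delta\in(0,1)$, and let $\kappa$ be small enough in terms of $\delta,p,K$. There is $c>0$ such that, for large $n$, with probability at least $1-e^{-cn^2}$, every $z$ with $|z|\le e^n$ satisfies*
$$\log\mathcal V(z)\ge nL(z)-\delta n-k\log(1+|z|)-\sum_{j\le k}\log(1+s_j(M)).\tag{7}$$

*Proof.* Let $y$ be a row of $M$. Fix $u\in\mathbb C^n$ and a subspace $E\subset\mathbb C^n$ of codimension at least $k$. Then $\operatorname{dist}(y-u,E)=|(y-u)\Pi|$ for an orthogonal projection $\Pi$ of rank at least $k$.

There is an isometry $V\in\mathbb F^{n\times k}$ such that $|xV|\le\sqrt2\,|x\Pi|$ for all rows $x\in\mathbb F^n$. This is clear for $\mathbb F=\mathbb C$. For $\mathbb F=\mathbb R$, we have $|x\Pi|^2=x(\operatorname{Re}\Pi)x^{\mathsf T}$. The real matrix $\operatorname{Re}\Pi=(\Pi+\overline\Pi)/2\succeq\Pi/2$ has at least $k$ eigenvalues that are at least $1/2$, and we take the corresponding eigenvectors.

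So the event $\operatorname{dist}(y-u,E)\le t$ confines $yV$ to a fixed ball of radius $3t$, whose volume is at most $(Ct/\sqrt k)^{\beta k}$. Put $m=\beta(1-1/p)k/4$, which is at least $1$ for large $n$. Lemma 6 gives
$$\mathbb P(\operatorname{dist}(y-u,E)\le t)\le(C_1t/\kappa)^{4m},\qquad C_1=C_1(p,K).$$
Integrating this bound,
$$\mathbb E\operatorname{dist}(y-u,E)^{-2m}\le2(C_1/\kappa)^{2m}\le(2C_1/\kappa)^{2m}.\tag{8}$$

Fix $z$ and put $G=H_zH_z^*$. Expanding in principal minors,
$$\mathcal R(z):=\prod_{i\le n-k}\Big(1+\frac{\eta^2}{s_i(H_z)^2}\Big)=\frac{\det(G+\eta^2)}{\det G}=\sum_{\mathcal J\subset\{1,\dots,n-k\}}\eta^{2|\mathcal J|}\,\frac{\det G_{\mathcal J^c,\mathcal J^c}}{\det G}.$$
For a given $\mathcal J$, order the rows of $H_z$ so that those in $\mathcal J$ come last. The last ratio is then $\prod_{i\in\mathcal J}d_i^{-2}$, where $d_i$ is the distance from row $i$ to the span of the earlier rows. By (8) and successive conditioning, its $L^m$ norm is at most $(2C_1/\kappa)^{2|\mathcal J|}$. If $8C_1^2\kappa^2\le\delta$, Minkowski's inequality gives
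$$\|\mathcal R(z)\|_{L^m}\le(1+4C_1^2\kappa^2)^n\le e^{\delta n/2}.$$
Hence $\mathbb P(\mathcal R(z)>e^{\delta n})\le e^{-\delta nm/2}$.

Take a net of the disc $|z|\le e^n$ with mesh $\eta e^{-\delta n/2}/n$ and $e^{O(n)}$ points. With probability at least $1-e^{-cn^2}$, we have $\mathcal R(z_0)\le e^{\delta n}$ at every net point $z_0$. This implies $s_{n-k}(H_{z_0})\ge\eta e^{-\delta n/2}$. So if $z$ is within one mesh of $z_0$, then $s_i(H_z)\ge(1-1/n)s_i(H_{z_0})$ for all $i$. Thus $\mathcal R(z)\le16e^{\delta n}\le e^{2\delta n}$ on the whole disc.

Finally, interlacing gives $s_i(H_z)\ge s_{i+k}(M-z)$. Therefore
$$\log\mathcal V(z)\ge\tfrac12\log\det(G+\eta^2)-\delta n\ge nL(z)-\tfrac12\sum_{j\le k}\log\big(s_j(M-z)^2+\eta^2\big)-\delta n.$$
Since $(s_j(M-z)^2+\eta^2)^{1/2}\le(1+s_j(M))(1+|z|)$, this gives (7). $\square$

The next lemma is deterministic. Put
$$G_{il}=\log\max(|\lambda_i-\lambda_l|,1/n),\qquad\Sigma=\frac1{n^2}\sum_{i,l=1}^nG_{il}.$$

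**Lemma 9.** *The number $\mathcal D=\int L\,d\mu_M-\Sigma+1/(n\eta)$ is nonnegative, and $d(\mu_M,\mu_M^\eta)\le1/n+\sqrt{\mathcal D}$.*

*Proof.* Write $\mu=\mu_M$ and $\nu=\mu_M^\eta$. The logarithmic potential of $\nu$ is $L$. Let $\mu'$ be the convolution of $\mu$ with the uniform measure on the circle of radius $1/n$. Its potential is
$$u'(z)=\frac1n\sum_i\log\max(|z-\lambda_i|,1/n).$$
The function $u=u'-L$ is Lipschitz and satisfies $\Delta u=2\pi(\mu'-\nu)$. Both $u$ and $\nabla u$ are $O(1/|z|)$ at infinity. Green's formula and Fubini's theorem give
$$\frac1{2\pi}\int|\nabla u|^2=-\int u\,d(\mu'-\nu)=-\int u'\,d\mu'+2\int L\,d\mu'-\int L\,d\nu.$$
We bound the three terms.

- Since $u'$ is subharmonic, $\int u'\,d\mu'\ge\int u'\,d\mu=\Sigma$.
- Since $L$ is $1/(2\eta)$-Lipschitz, $\int L\,d\mu'\le\int L\,d\mu+1/(2n\eta)$.
- Since $L(z)\ge\frac1n\log|\det(M-z)|=\int\log|z-\zeta|\,d\mu(\zeta)$, Fubini's theorem gives $\int L\,d\nu\ge\int L\,d\mu$.

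Hence $\int|\nabla u|^2\le2\pi\mathcal D$. It follows that
$$\Big|\int f_j\,d(\mu'-\nu)\Big|=\frac1{2\pi}\Big|\int\nabla f_j\cdot\nabla u\Big|\le\sqrt{\mathcal D}.$$
Also $|\int f_j\,d(\mu-\mu')|\le1/n$. $\square$

*Proof of Theorem 4.* **Step 1: parameters.** Put $\delta=\varepsilon^2/7$. Choose $K'\ge1$ so that
$$K^p(K')^{1-p}\le\min\{1/2,\ (p-1)\delta/2\}.$$
Then choose $\kappa$ so small that Lemma 8 applies, that $\eta=\kappa^2<\varepsilon$, and that
$$2\kappa\Big[\log\frac{2K'C_0}\kappa+\frac3q\log\Big(1+\frac R\kappa\Big)+\frac Rq+\log\frac1\eta\Big]\le\delta.\tag{9}$$

**Step 2: reduction to bounded densities.** Let $h$ be the density of an entry of $\sqrt n\,Y$. Put $\tilde h=\min(h,K')/\int\min(h,K')$. Since $\int_{h>K'}h\le K^p(K')^{1-p}\le1/2$, we have $\tilde h\le2K'$. Also
$$\int_{h>0}h^p\tilde h^{1-p}\le1+K^p(K')^{1-p}\le e^{(p-1)\delta/2}.$$
Let $\widetilde{\mathbb P}$ be the law obtained by making this replacement in all $nk$ entries of $Y$. By Hölder's inequality, every event $\mathcal B$ satisfies
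$$\mathbb P(\mathcal B)\le\big(e^{\delta nk/2}\,\widetilde{\mathbb P}(\mathcal B)\big)^{1-1/p}.$$
Take
$$\mathcal B=\big\{\Theta(M)>e^{\delta nk}(2K'C_0/\rho)^{\beta k^2}\big\}.$$
Proposition 7, applied conditionally on $H$, gives $\widetilde{\mathbb P}(\mathcal B)\le e^{-\delta nk}$. Hence $\mathbb P(\mathcal B)\le e^{-cn^2}$.

**Step 3: a lower bound on every resultant.** Since $M$ has a density, its eigenvalues are almost surely distinct. Assume that they are distinct, that $m_q(M)\le R$, that $\mathcal B$ does not occur, and that the conclusion of Lemma 8 holds. It suffices to deduce that $d(\mu_M,\mu_M^\eta)\le\varepsilon$ for large $n$.

We have $|\lambda_i|\le(Rn)^{1/q}\le e^n$. Jensen's inequality and Weyl's inequality give, respectively,
$$\sum_{j\le k}\log(1+s_j(M))\le\frac kq\log\Big(1+\frac R\rho\Big),\qquad\frac1n\sum_i\log(1+|\lambda_i|)\le\frac Rq.\tag{10}$$
Bound each term of $\Theta(M)$ by the whole sum, and apply (7) at $z=\lambda_i$. For every admissible $I$, we get
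$$\sum_{i\in I,\,l\notin I}G_{il}\ \ge\ \log\operatorname{Res}(I)\ \ge\ \sum_{i\in I}\big[nL(\lambda_i)-k\log(1+|\lambda_i|)\big]-nk\,\omega,\tag{11}$$
where
$$\omega=2\delta+\rho\log\frac{2K'C_0}\rho+\frac{3\rho}q\log\Big(1+\frac R\rho\Big).$$

**Step 4: averaging over $I$.** Split the eigenvalues into $\lfloor n/2\rfloor$ pairs, leaving one out if $n$ is odd. When $\mathbb F=\mathbb R$, pair each non-real eigenvalue with its conjugate, and pair the real eigenvalues among themselves. Let $I$ be the union of $k/2$ pairs chosen uniformly at random. Then $I$ is admissible.

For all but at most one index $i$, the event $i\in I$ has probability $\rho+O(1/n)$. For all but $O(n)$ ordered pairs $(i,l)$, the event $\{i\in I,\ l\notin I\}$ has probability $\rho(1-\rho)+O(1/n)$. All the numbers $G_{il}$, $L(\lambda_i)$ and $\log(1+|\lambda_i|)$ are $O(\log n)$.

Average (11) over $I$, divide by $nk=\rho n^2$, and use (10). This gives
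$$(1-\rho)\Sigma\ge\int L\,d\mu_M-\frac{\rho R}q-\omega-O\Big(\frac{\log n}n\Big).$$
Since $L\ge\log\eta$, condition (9) yields
$$(1-\rho)\Big(\int L\,d\mu_M-\Sigma\Big)\le\rho\log\frac1\eta+\frac{\rho R}q+\omega+o(1)\le3\delta+o(1).$$
As $\rho\le1/2$, we get $\mathcal D\le6\delta+o(1)$. Lemma 9 now gives $d(\mu_M,\mu_M^\eta)\le\varepsilon$ for large $n$. $\square$

## 5. The large entries determine the spectrum

We return to $M=X/\sqrt n$ under assumption (D). We use the square case of a theorem of Dozier and Silverstein [9, Theorem 1.1].

> Let $B_n\in\mathbb C^{n\times n}$ be deterministic. Suppose that the empirical distribution of its singular values converges weakly to a probability measure $\nu$. Then that of $B_n+X/\sqrt n$ converges weakly, almost surely, to a deterministic probability measure $\hat\nu$. For $\operatorname{Im}\zeta>0$, the function $g(\zeta)=\int(s^2-\zeta)^{-1}\,d\hat\nu(s)$ satisfies
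> $$g=\int\frac{1+g}{s^2-(1+g)^2\zeta}\,d\nu(s).$$

**Lemma 10.** *Fix $q,\eta\in(0,1]$ and $R<\infty$. Then $\mathbb E\,L_{B+X/\sqrt n}(z,\eta)-U_B^\eta(z)\to0$ as $n\to\infty$, uniformly over $B\in\mathbb C^{n\times n}$ with $m_q(B)\le R$ and over $z$ in compact sets.*

*Proof.* Replacing $B$ by $B-z$ and enlarging $R$, we may take $z=0$. By tightness, it suffices to treat a sequence $B_n$ whose singular value distributions converge to some $\nu$. A subsequence can be completed to a full sequence using diagonal matrices.

Put $\ell(w)=\frac12\int\log(s^2+w^2)\,d\nu(s)$, and define $\hat\ell$ from $\hat\nu$ in the same way. Both $m_q(B_n)$ and $\mathbb E\,m_q(B_n+X/\sqrt n)$ are bounded, so the logarithms are uniformly integrable. With Lemma 5(3), this gives
$$\mathbb E\,L_{B_n+X/\sqrt n}(0,\eta)\to\hat\ell(\eta),\qquad U_{B_n}^\eta(0)\to u(\eta):=\sup_{w>0}\{\ell(w)-(w-\eta)^2/2\}.$$

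It remains to show that $u=\hat\ell$ on $(0,\infty)$. Put $h(\eta)=\hat\ell'(\eta)=\eta\,g(-\eta^2)$ and $w(\eta)=\eta+h(\eta)$. Letting $\zeta\to-\eta^2$ in the equation for $g$ gives $h(\eta)=\ell'(w(\eta))$.

So $w(\eta)$ is a critical point of $\ell(w)-(w-\eta)^2/2$. This expression is concave as a function of $w^2$, so the critical point is a maximizer. Thus $u=\ell(\eta+h)-h^2/2$, and
$$u'=h(1+h')-hh'=h=\hat\ell'.$$
Both $u(\eta)$ and $\hat\ell(\eta)$ equal $\log\eta+o(1)$ as $\eta\to\infty$. Hence $u=\hat\ell$. $\square$

For $b\ge1$, decompose the matrix as in [6]:
$$M=A+S,\qquad S_{ij}=M_{ij}\mathbf 1_{\{|X_{ij}|>b\}}.$$

**Proposition 11.** *Assume (D). For all $\varepsilon\in(0,1)$, $q\in(0,1]$ and $R>0$, there are $c>0$, $b_0$ and $n_0$ such that, for all $b\ge b_0$ and $n\ge n_0$,*
$$\mathbb P\big(m_q(S)\le R,\ d(\mu_M,\mathfrak b_S)>6\varepsilon\big)\le c^{-1}e^{-cn^2/b^4}.$$

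*Proof.* Call an event *negligible* if its probability satisfies a bound of this form. We work on the event $m_q(S)\le R$. Put $v=\mathbb E|\xi|^2$.

By Hoeffding's inequality, $m_2(A)\le v+1$ outside a negligible event. In that case $m_q(M)\le R+v+2$. Theorem 4 then gives $\eta\in(0,\varepsilon)$, independent of $b$, such that $d(\mu_M,\mu_M^\eta)\le\varepsilon$ outside a negligible event.

Choose $j_0$ with $2^{1-j_0}\le\varepsilon$. It suffices to prove, for each $f=f_j$ with $j\le j_0$, that $|\int f\,d(\mu_M^\eta-\mathfrak b_S)|\le4\varepsilon$ outside a negligible event. Put
$$\Lambda(B)=\int f\,d\mu_B^\eta=\frac1{2\pi}\int\Delta f(z)\,L_B(z,\eta)\,dz.$$

*Concentration.* We follow Guionnet and Zeitouni [12]. Let $\phi(s)=\frac12\log(s^2+\eta^2)$. Let $\phi_1$ agree with $\phi$ on $[-\eta,\eta]$ and follow the tangent lines outside this interval. Put $\phi_2=\phi_1-\phi$. Both $\phi_1$ and $\phi_2$ are even, convex and $1/(2\eta)$-Lipschitz.

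The maps $B\mapsto\frac1{2n}\operatorname{tr}\phi_l(\mathcal H(B-z))$ are therefore convex and $1/(2\eta\sqrt n)$-Lipschitz for $\|\cdot\|_2$. Splitting $\Delta f$ into positive and negative parts, we see that $\Lambda(A+S)$ is a difference of two convex $1/(\eta n)$-Lipschitz functions of the entries of $\sqrt n\,A$.

Given $S$, these entries are independent and bounded by $b$. Talagrand's inequality [17, Theorem 2.1.13] says that a convex $1$-Lipschitz function of such variables deviates from its mean by more than $tb$ with probability at most $Ce^{-ct^2}$. So, outside a negligible event,
$$\big|\Lambda(M)-\mathbb E[\Lambda(M)\mid S]\big|\le\varepsilon.$$

*Resampling.* Let $\widetilde X$ be an independent copy of $X$. Put $X'_{ij}=X_{ij}$ if both $|X_{ij}|\le b$ and $|\widetilde X_{ij}|\le b$. Otherwise put $X'_{ij}=\widetilde X_{ij}$. Given $S$, the matrix $X'$ has the law of $X$.

Let $v_b=\mathbb E[|\xi|^2;|\xi|>b]$. The conditional mean of $|X'_{ij}-\sqrt nA_{ij}|^2$ equals $v$ if $S_{ij}\ne0$, and is at most $4v_b$ otherwise. Let $N_S$ be the number of nonzero entries of $S$. Lemma 5(2) with $q=1$ gives
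$$\big|\mathbb E[\Lambda(M)-\Lambda(S+X'/\sqrt n)\mid S]\big|\le\eta^{-1}\big(4v_b+vN_S/n^2\big)^{1/2}.$$
Choose $b_0$ so that $4v_{b_0}+v\,\mathbb P(|\xi|>b_0)\le(\varepsilon\eta)^2/2$. By Hoeffding's inequality for $N_S$, the right side is at most $\varepsilon$ outside a negligible event.

*The mean.* By Lemma 10, for large $n$,
$$\Big|\mathbb E[\Lambda(S+X'/\sqrt n)\mid S]-\frac1{2\pi}\int\Delta f\,U_S^\eta\Big|\le\varepsilon.$$
By Lemma 5(3), $\frac1{2\pi}\int\Delta f\,U_S^\eta$ is within $\varepsilon$ of $\int f\,d\mathfrak b_S$. Adding the four errors completes the proof. $\square$

## 6. Proofs of Theorems 1 and 3

*Proof of Theorem 1.* Take $b=(\log n)^{2/\alpha}$ and $q=\min(\alpha,1)$. Since $\psi(x)\ge a|x|^\alpha$, every square matrix $B$ over $\mathbb F$ satisfies
$$m_q(B)^{\alpha/q}\le m_\alpha(B)\le\Psi(B)/a.\tag{12}$$

**The rate function.** By construction, $J$ is lower semicontinuous. The level set $\{J\le s\}$ lies in the closure of $\{\mathfrak b_B:\Psi(B)\le s+1\}$, which is compact by (12) and Lemma 5(5). So $J$ is good.

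Taking $B=0$ shows that $J(\mu_\circ)=0$. Conversely, if $\Psi(B_m)\to0$, then $\mathfrak b_{B_m}\to\mu_\circ$ by (1) and (12). So $J$ has no other zero.

**The cost of the sparse part.** Let $0<\theta<\theta'<1$. By (T1),
$$\mathbb E[e^{\theta\psi(\xi)};|\xi|>b]\le Ce^{-(\theta'-\theta)a\log^2n}=o(n^{-2}).$$
In particular, $\mathbb P(|\xi|>b)=o(n^{-2})$. By homogeneity,
$$n^{1+\alpha/2}\Psi(S)=\sum_{i,j}\psi(X_{ij})\mathbf 1_{\{|X_{ij}|>b\}}.$$
Hence $\mathbb E\exp(\theta n^{1+\alpha/2}\Psi(S))\to1$. Markov's inequality, followed by $\theta\uparrow1$, gives
$$\limsup_{n\to\infty}n^{-1-\alpha/2}\log\mathbb P(\Psi(S)\ge s)\le-s\qquad(s\ge0).\tag{13}$$

**Exponential equivalence.** By (12) and Proposition 11, for all $\varepsilon\in(0,1)$ and $s>0$, and for large $n$,
$$\mathbb P(d(\mu_M,\mathfrak b_S)>6\varepsilon)\le\mathbb P(\Psi(S)\ge s)+c^{-1}e^{-cn^2/b^4}.$$
We have $n^2/b^4\gg n^{1+\alpha/2}$, and $s$ is arbitrary. So $\mu_M$ and $\mathfrak b_S$ are exponentially equivalent at speed $n^{1+\alpha/2}$. An LDP with a good rate function passes to an exponentially equivalent sequence [8, Theorem 4.2.13]. It therefore suffices to prove the LDP for $\mathfrak b_S$.

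**Upper bound.** If $\mathfrak b_S$ lies in a closed set $\mathcal F$, then $\Psi(S)\ge J(\mathfrak b_S)\ge\inf_{\mathcal F}J$. Apply (13).

**Lower bound.** Let $\mathcal O$ be open. Let $B\in\mathbb F^{N\times N}$ satisfy $\mathfrak b_B\in\mathcal O$ and $\Psi(B)<\infty$. Let $B_n$ be the $n\times n$ block diagonal matrix made of $\lfloor n/N\rfloor$ copies of $B$ and a zero block. Then $L_{B_n}=t_nL_B+(1-t_n)L_0$ with $t_n\to1$. By Lemma 5(2) and (3), $\mathfrak b_{B_n}\to\mathfrak b_B$.

For small $\gamma>0$, let $\mathcal E_n$ be the event that

- $|M_{ij}-(B_n)_{ij}|<\gamma$ whenever $(B_n)_{ij}\ne0$, and
- $|X_{ij}|\le b$ whenever $(B_n)_{ij}=0$.

For large $n$, on $\mathcal E_n$ the matrices $S$ and $B_n$ have the same nonzero positions, and $\|S-B_n\|\le N\gamma$. By (1), if $\gamma$ is small enough, then $\mathcal E_n$ implies $\mathfrak b_S\in\mathcal O$ for large $n$.

Independence, (T2) with $t=\sqrt n$, and $\mathbb P(|\xi|>b)=o(n^{-2})$ give
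$$\liminf_{n\to\infty}n^{-1-\alpha/2}\log\mathbb P(\mathcal E_n)\ge-\Psi(B).$$
The infimum of $\Psi(B)$ over such $B$ equals $\inf_{\mathcal O}J$. $\square$

*Proof of Theorem 3.* Let $\varepsilon\in(0,1)$. By (1), there is $\delta\in(0,1)$ such that $m_2(S)\le\delta$ implies $d(\mathfrak b_S,\mu_\circ)\le\varepsilon$. Take $b_0$ from Proposition 11 with $q=R=1$. Choose a constant $b\ge b_0$ such that
$$\log\mathbb E\exp\big(\theta|\xi|^2\mathbf 1_{\{|\xi|>b\}}\big)\le\theta\delta/2.$$
Then $\mathbb P(m_2(S)>\delta)\le e^{-\theta\delta n^2/2}$. Together with Proposition 11, this gives
$$\mathbb P(d(\mu_M,\mu_\circ)>7\varepsilon)\le e^{-cn^2}$$
for large $n$.

By Markov's inequality, $\mathbb P(m_2(M)>R')\le e^{-n^2}$ for a large constant $R'$. By Weyl's inequality, $\int|z|^2\,d\mu_M\le m_2(M)$. Among measures with second moment at most $R'$, weak convergence implies convergence in $W_1$. Choosing $\varepsilon$ small in terms of $r$ and $R'$ proves the upper bound.

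For the lower bound, choose $x_0$ with $\mathbb P(|\xi-x_0|\le1/2)>0$. With probability at least $e^{-Cn^2}$, all entries of $X$ are within $1/2$ of $x_0$. Subtracting the constant matrix, which has rank one, we then get
$$\int|z|\,d\mu_M\le m_1(M)\le\frac{|x_0|}{\sqrt n}+\frac12.$$
Since $\int|z|\,d\mu_\circ=2/3$, this gives $W_1(\mu_M,\mu_\circ)\ge1/6-o(1)$. $\square$

## 7. Proof of Theorem 2

**Lower bound.** Let $\varrho^2>1+r^2$, and let $x\in\mathbb F$ satisfy $|x|=1$ and $\psi(x)<\infty$. Let $B$ be $\varrho x$ times the cyclic permutation matrix of size $N$. Then $\Psi(B)=\varrho^\alpha\psi(x)$. The matrix $B$ is normal, with eigenvalues $\lambda_j$ equally spaced on the circle of radius $\varrho$.

Choose $r'>r$ with $\varrho^2>1+r'^2$. As $N\to\infty$, uniformly for $|z|\le r'$,
$$\frac1N\sum_j|\lambda_j-z|^{-2}\to\frac1{\varrho^2-|z|^2}<1.$$
So, for large $N$, the inequality $\log(1+t)\le t$ gives
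$$L_B(z,w)\le\frac1N\log|\det(B-z)|+\frac{w^2}2\qquad(z\in D_{r'},\ w>0).$$
Hence $U_B(z)=\frac1N\log|\det(B-z)|$ on $D_{r'}$. This function is harmonic there, so $\mathfrak b_B(\overline{D_r})=0$.

Thus $\mathfrak b_B$ lies in the open set $\{\mu:\mu(\overline{D_r})<\delta\}$ for every $\delta>0$. Apply Theorem 1, and then let $\varrho^2\downarrow1+r^2$ and $\psi(x)\to a$.

**Upper bound.** The sets $\{\mu:\mu(D_r)\le\delta\}$ are closed, and they decrease to $\{\mu:\mu(D_r)=0\}$ as $\delta\downarrow0$. Since $J$ is good, it suffices to prove
$$\mu(D_r)=0\quad\Longrightarrow\quad J(\mu)\ge a(1+r^2)^{\alpha/2}.$$

Assume that $\mu(D_r)=0$ and $J(\mu)<\infty$. Choose $B_m$ with $\mathfrak b_{B_m}\to\mu$ and $\Psi(B_m)\to J(\mu)$. By (12), Lemma 5(1)–(2) and the Arzelà–Ascoli theorem, we may assume that $L_{B_m}\to L$ locally uniformly on $\mathbb C\times(0,\infty)$. Put $U=\sup_{w>0}(L-w^2/2)$.

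Restricting the suprema defining $U$ and $U_{B_m}$ to $w\in[\eta,1]$ changes them by at most $\eta^2/2$. Hence $U_{B_m}\to U$ locally uniformly. So $U$ is continuous, $\Delta U=2\pi\mu$, and $U$ is harmonic in $D_r$.

Let $\overline L(w)$ be the mean of $L(\cdot,w)$ on the circle $|z|=r$. The mean value property of $U$ gives
$$\overline L(w)\le U(0)+w^2/2\qquad(w>0).\tag{14}$$

*Step 1: $U(0)=L(0,0+)$.* Put $Z=B-z$. Differentiation and the arithmetic–geometric mean inequality give
$$\Delta_zL_B=\frac{2w^2}N\operatorname{tr}\big[(Z^*Z+w^2)^{-1}(ZZ^*+w^2)^{-1}\big]\ge2w^2e^{-4L_B}.$$
This inequality passes to $L$ in the sense of distributions. So $L(0,w)<\overline L(w)$ for every $w>0$. By (14), the supremum defining $U(0)$ is not attained at any $w>0$. Therefore $U(0)=L(0,0+)$.

*Step 2: the number $\varrho=e^{U(0)}$ satisfies $\varrho^2\ge1+r^2$.* Put
$$\Phi(t,w)=\frac1{4\pi}\int_0^{2\pi}\log\big(|e^{t+i\theta}-r|^2+w^2\big)\,d\theta.$$
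This is a circular mean of a subharmonic function, so it is convex in $t$. For invertible $B$, Weyl's inequality for $B-z$ and then Jensen's inequality give
$$\overline{L_B}(w)\ge\frac1N\sum_j\Phi(\log|\lambda_j(B)|,w)\ge\Phi\Big(\frac1N\log|\det B|,\,w\Big).$$
Apply this to the matrix obtained from $B_m$ by replacing each singular value $s$ with $(s^2+\epsilon^2)^{1/2}$. That matrix is within $\epsilon$ of $B_m$ in operator norm. By Lemma 5(2),
$$\overline{L_{B_m}}(w)\ge\Phi(L_{B_m}(0,\epsilon),w)-\epsilon/w.$$
Let $m\to\infty$ and then $\epsilon\to0$. Step 1 and (14) give
$$\Phi(\log\varrho,w)\le\log\varrho+w^2/2\qquad(w>0).$$
Since $\Phi(\log\varrho,0)=\log\max(\varrho,r)$, we get $\varrho\ge r$. Now subtract $\log\varrho$, divide by $w^2/2$, and let $w\to0$. Fatou's lemma gives
$$\frac1{\varrho^2-r^2}=\frac1{2\pi}\int_0^{2\pi}\frac{d\theta}{|\varrho e^{i\theta}-r|^2}\le1.$$

*Step 3: the cost.* By the arithmetic–geometric mean inequality and (12),
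$$e^{\alpha L_{B_m}(0,\epsilon)}\le m_\alpha(B_m)+\epsilon^\alpha\le\Psi(B_m)/a+\epsilon^\alpha.$$
Letting $m\to\infty$ and then $\epsilon\to0$ gives $J(\mu)\ge a\varrho^\alpha\ge a(1+r^2)^{\alpha/2}$. $\square$

## References

[1] F. Augeri, Large deviations principle for the largest eigenvalue of Wigner matrices without Gaussian tails, *Electron. J. Probab.* 21 (2016).

[2] F. Augeri, On heavy-tail phenomena in some large-deviations problems, *Comm. Pure Appl. Math.* 73 (2020).

[3] S. Belinschi, Z. Yin and P. Zhong, The Brown measure of a sum of two free random variables, one of which is triangular elliptic, arXiv:2209.11823.

[4] G. Ben Arous and O. Zeitouni, Large deviations from the circular law, *ESAIM Probab. Stat.* 2 (1998).

[5] R. Bhatia, *Matrix Analysis*, Springer, 1997.

[6] C. Bordenave and P. Caputo, A large deviation principle for Wigner matrices without Gaussian tails, *Ann. Probab.* 42 (2014), 2454–2496.

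[7] D. Chafaï, A. Hardy and M. Maïda, Concentration for Coulomb gases and Coulomb transport inequalities, *J. Funct. Anal.* 275 (2018); arXiv:1610.00980.

[8] A. Dembo and O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed., Springer, 1998.

[9] R. B. Dozier and J. W. Silverstein, On the empirical distribution of eigenvalues of large dimensional information-plus-noise-type matrices, *J. Multivariate Anal.* 98 (2007), 678–694.

[10] A. Edelman, E. Kostlan and M. Shub, How many eigenvalues of a random matrix are real?, *J. Amer. Math. Soc.* 7 (1994).

[11] B. Groux, Asymptotic freeness for rectangular random matrices and large deviations for sample covariance matrices with sub-Gaussian tails, arXiv:1505.05733.

[12] A. Guionnet and O. Zeitouni, Concentration of the spectral measure for large matrices, *Electron. Commun. Probab.* 5 (2000).

[13] Y. Han, Large deviations of the spectral radius of iid subgaussian random matrices, arXiv:2610.05498 (2026).

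[14] D. Petz and F. Hiai, Logarithmic energy as an entropy functional, *Contemp. Math.* 217 (1998).

[15] T. Ransford, *Potential Theory in the Complex Plane*, Cambridge University Press, 1995.

[16] M. Rudelson and R. Vershynin, Small ball probabilities for linear images of high-dimensional distributions, *Int. Math. Res. Not.* (2015).

[17] T. Tao, *Topics in Random Matrix Theory*, American Mathematical Society, 2012.

[18] T. Tao and V. Vu, with an appendix by M. Krishnapur, Random matrices: universality of ESDs and the circular law, *Ann. Probab.* 38 (2010), 2023–2065.

[19] P. Zhong, Brown measure of the sum of an elliptic operator and a free random variable in a finite von Neumann algebra, arXiv:2108.09844.
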